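\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks[2]

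\begin{document}

\title[Hartree scattering for infinitely many particles]{Global well-posedness and scattering for the mass-critical Hartree equation with infinitely many particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hartree equation for density matrices in dimension $d\geq3$. The interaction is the mass-critical potential $|x|^{-2}$, or any radial repulsive potential obeying the same bounds, such as the Yukawa potential. We prove that every nonnegative datum in the Schatten class $\Sch^\alpha$, $1\leq\alpha<\frac{2d}{2d-1}$, generates a global solution which scatters. The data may be arbitrarily large, and may have infinite trace and infinite energy. Up to the endpoint, this is the largest range of $\alpha$ in which the free flow obeys the spacetime bound that we prove.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the Hartree equation for density matrices in dimension $d\geq3$:
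\begin{equation}\label{H}
\begin{cases}
i\partial_t\gamma=[-\Delta+V*\rho_\gamma,\gamma],\\
\gamma(0)=\gamma_0\in\Sch^\alpha,\quad\gamma_0\geq0.
\end{cases}
\end{equation}
The unknown is a nonnegative compact operator on $L^2(\R^d)$. If $\gamma=\sum_j\mu_j|\phi_j\rangle\langle\phi_j|$ is its spectral decomposition, then its density and its Schatten norm are
\[
\rho_\gamma:=\sum_j\mu_j|\phi_j|^2,\qquad\|\gamma\|_{\Sch^\alpha}:=\Big(\sum_j\mu_j^\alpha\Big)^{1/\alpha}.
\]
We assume throughout that $V\in C^\infty(\R^d\setminus\{0\};\R)$ and that
\begin{equation}\label{A}
V\text{ is radial and nonincreasing in }|x|,\qquad|\nabla^kV(x)|\leq C_k|x|^{-2-k}\quad(k\geq0).
\end{equation}
In particular $V\geq0$. The main example is $V=|x|^{-2}$, which is the Coulomb interaction when $d=4$. Another is the Yukawa interaction $e^{-|x|}/|x|$.

Equation \eqref{H} is the mean-field model of a gas of fermions in which exchange effects are neglected. The $\mu_j$ are occupation numbers, and $\operatorname{Tr}\gamma$ is the number of particles. For $\gamma=|u\rangle\langle u|$ one recovers the scalar equation $i\partial_tu+\Delta u=(V*|u|^2)u$. The flow acts by unitary conjugation, so it conserves every Schatten norm. When $V=|x|^{-2}$, the scaling
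\[
\gamma(t,x,y)\mapsto\lambda^d\gamma(\lambda^2t,\lambda x,\lambda y)
\]
preserves both the equation and these norms, and the problem is critical in each $\Sch^\alpha$. For $\alpha>1$ the particle number is in general infinite, as is the energy.

Recall that a real potential $W\in L^2_{t,\mathrm{loc}}L_x^d$ generates a unitary propagator $U_W(t,t_0)$ for the equation $(i\partial_t+\Delta)v=Wv$; see \cite{Ya}.

\begin{definition}[Solution]
Let $I\ni0$ be an interval. A map $\gamma\in C(I;\Sch^\alpha)$ is a \emph{solution} of \eqref{H} if $\rho_\gamma\in L^2_{\mathrm{loc}}(I;L^{\frac d{d-1}}(\R^d))$ and $\gamma(t)=U_W(t,0)\gamma_0U_W(t,0)^*$, where $W=V*\rho_\gamma$.
\end{definition}

\begin{definition}[Scattering]
A global solution \emph{scatters} if there are $\gamma_\pm\in\Sch^\alpha$ such that
\[
\lim_{t\to\pm\infty}\|\gamma(t)-e^{it\Delta}\gamma_\pm e^{-it\Delta}\|_{\Sch^\alpha}=0.
\]
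\end{definition}

For data of finite trace, the Cauchy problem goes back to Bove, Da Prato and Fano \cite{BDF} and Chadam \cite{Ch}. Castella \cite{Ca} dispensed with finite energy for the Schr\"odinger--Poisson system. Large data scattering in the energy space was proved for the scalar equation by Ginibre and Velo \cite{GV1} and Nakanishi \cite{Na}; see de Suzzoni \cite{dS} for mixed states with a contact interaction. For the scalar equation with $V=|x|^{-2}$ and data in $L^2$, scattering was obtained by Miao, Xu and Zhao \cite{MXZ} under radial symmetry, and recently by Ma, Miao, Rosenzweig and Zheng \cite{MMRZ} in general.

Data of infinite trace became accessible through the Strichartz inequality for orthonormal functions of Frank, Lewin, Lieb and Seiringer \cite{FLLS}. Frank and Sabin \cite{FS} extended this inequality and deduced global well-posedness in $\Sch^{2r/(r+1)}$ for $V\in L^{r'}$, $1\leq r<\frac{d+1}{d-1}$. Such interactions are subcritical, and the proof iterates a local result. It gives no information as $t\to\infty$, and it does not apply to $|x|^{-2}$. The scattering results for infinite trace that we know of are perturbative. They concern small data, as in Hoshiya \cite{Ho}, or small perturbations of homogeneous states, as in Lewin and Sabin \cite{LS} and Chen, Hong and Pavlovi\'c \cite{CHP}. The recent works \cite{HH,KLYY} on states of infinite rank also assume smallness. To our knowledge, scattering for all large data in a class $\Sch^\alpha$ with $\alpha>1$ was not known for any nonzero interaction, and for $V=|x|^{-2}$ even global existence was open.

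Our main result answers both questions.

\begin{theorem}\label{main}
Let $d\geq3$, let $V$ satisfy \eqref{A}, and let $1\leq\alpha<\frac{2d}{2d-1}$. For every $0\leq\gamma_0\in\Sch^\alpha$, equation \eqref{H} has a unique global solution. This solution scatters, and
\begin{equation}\label{bound}
\|\rho_\gamma\|_{L_t^2L_x^{\frac d{d-1}}(\R\times\R^d)}\leq C(\|\gamma_0\|_{\Sch^\alpha}).
\end{equation}
The map $\gamma_0\mapsto\gamma\in L^\infty(\R;\Sch^\alpha)$ is Lipschitz on bounded sets, and the maps $\gamma_0\mapsto\gamma_\pm$ are bijections of the nonnegative cone of $\Sch^\alpha$.
\end{theorem}

\begin{remark}
For $V=|x|^{-2}$ and $\gamma_0$ of rank one, this is the defocusing theorem of \cite{MMRZ}. We use the method of that paper, but not its result. For general $V$ the theorem appears to be new even in rank one.
\end{remark}

\begin{remark}
By \cite[Proposition 1]{FLLS}, the bound \eqref{bound} fails for $V=0$ as soon as $\alpha>\frac{2d}{2d-1}$. We do not treat the endpoint, nor do we decide whether scattering persists for larger $\alpha$ with another spacetime norm. Attractive interactions are not considered.
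\end{remark}

\subsection{Outline of the proof}
We write $\gamma=\sum_j\lambda_j|u^j\rangle\langle u^j|$, up to a constant, with the fixed weights $\lambda_j=j^{-1/\alpha}$ and a system $u=(u^j)$ obeying Bessel's inequality. We regard $u$ as one function with values in a weighted $\ell^2$ space whose weights $\omega_j\leq\lambda_j$ are summable. This provides a finite conserved substitute for the mass. We can then run the concentration--compactness method of Kenig and Merle \cite{KM}, in the form of Tao, Vi\c{s}an and Zhang \cite{TVZ}. If the theorem fails, there is an almost-periodic solution with frequency scale $N(t)\lesssim1$ and frequency center $\xi(t)$. Following Dodson \cite{D1}, we distinguish the \emph{rapid frequency cascade}, $\int_0^\infty N^3dt<\infty$, from the \emph{quasi-soliton}, $\int_0^\infty N^3dt=\infty$.

\subsubsection{Long-time Strichartz estimate}
The idea that we take from \cite{MMRZ} is to prove Dodson's long-time estimate in the Lorentz endpoint space $L_t^2L_x^{\frac{2d}{d-2},2}$. There the mean field acts as a potential in $L^{d/2,\infty}$. Its low-frequency part is handled by a bilinear estimate after a second dyadic decomposition, performed on the kernel $V$; this last device originates in \cite{CCL}.

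The $L^{d/2,\infty}$ bound of \cite{MMRZ} comes from the mass, and it fails here. We factor the density into a piece controlled by the substitute mass and a piece controlled at fixed time by Bessel's inequality. The double decomposition then gives a pointwise bound $(\mathcal A\mathcal B)^{1/2}$ for the low-frequency field, where $\mathcal B\in L_t^\infty L_x^{d/2,\infty}$ and $\mathcal A$ obeys a bilinear estimate (Lemma \ref{low}). We also need an estimate that is square summable over frequencies, as in \cite{D2}. We obtain it from a flux identity in the spirit of Planchon and Vega \cite{PV}.

\subsubsection{Rigidity}
Neither the energy nor the interaction Morawetz functional of $\gamma$ is defined. We form these quantities from the orbitals with $j<n$, and treat the others as the source of an external force. The retained orbitals have mass of order $n^{1-1/\alpha}$. We show that the external force has size $n^{-1/(2d)}$ on long time intervals (Proposition \ref{tail}). Since $1-\frac1\alpha<\frac1{2d}$, both scenarios are excluded by taking $n$ large.

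Section \ref{prelim} contains the linear estimates and the local theory, and Section \ref{reduce} the reduction to an almost-periodic solution. The long-time Strichartz estimate is proved in Section \ref{long}. The two scenarios are excluded in Sections \ref{cascade} and \ref{quasi}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
We fix the exponents
\[
2^*=\tfrac{2d}{d-2},\quad2_*=\tfrac{2d}{d+2},\quad q=\tfrac d{d-1},\quad s=\tfrac{2d}{2d-3},\quad\beta=\tfrac{2d}{2d-1}.
\]
We write $\|\cdot\|_r$ and $\|\cdot\|_{r,a}$ for the Lebesgue and Lorentz norms on $\R^d$. We shall use the embeddings $\dot H^1\subset L^{2^*,2}\subset L^{2^*}$, $L^{2_*}\subset L^{2_*,2}$ and $L^s\subset\dot H^{(3-d)/2}$, and the H\"older inequalities \cite{ON}
\[
L^{d,\infty}\cdot L^2\subset L^{2_*,2},\qquad L^{d,\infty}\cdot L^{2^*,2}\subset L^2,\qquad L^{2^*,2}\cdot L^{2_*,2}\subset L^1.
\]
We set $X(I):=L^2(I;\dot H^{(3-d)/2})$.

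Frequencies $k,\mu,M,R,L$ belong to $2^{\mathbb Z}$. Fix a smooth radial nonincreasing $\varphi$, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. Let $P_{\leq M}=\varphi(-i\nabla/M)$, $P_{>M}=1-P_{\leq M}$ and $P_M=P_{\leq M}-P_{\leq M/2}$.

Let $\cV$ be the set of all $V$ satisfying \eqref{A} with given constants $C_k$. It is compact in $C^\infty_{\mathrm{loc}}(\R^d\setminus\{0\})$ and invariant under $V\mapsto N^2V(N\cdot)$. All estimates below are uniform in $V\in\cV$. If $V_n\to V$ in $\cV$ and $f\in L_t^2L_x^q$, then $V_n*f\to V*f$ in $L_t^2L_x^d$ by dominated convergence. A dyadic decomposition of $V$ gives $|\nabla^j\widehat V(\zeta)|\lesssim_j|\zeta|^{2-d-j}$. Hence
\begin{equation}\label{Phi}
|P_\mu V(x)|\lesssim\Phi_\mu(x):=\mu^2\langle\mu x\rangle^{-d-2}.
\end{equation}
By the Hardy--Littlewood--Sobolev inequality and Mikhlin's theorem,
\begin{equation}\label{Vmap}
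\|V*f\|_d+\|\nabla V*f\|_{d/2}\lesssim\|f\|_q,\qquad\|\nabla V*f\|_{\dot H^{(d-3)/2}}\lesssim\|f\|_{\dot H^{(3-d)/2}}.
\end{equation}
Since $\|\Phi_\mu\|_{2d/5}\sim\mu^{-1/2}$, Young's inequality gives
\begin{equation}\label{Vhigh}
\|V*f\|_d\lesssim R^{-1/2}\|f\|_s\quad\text{if }\widehat f\text{ vanishes on }\{|\zeta|<R/2\}.
\end{equation}

\subsection{Bessel systems}
Fix $1<\alpha<\beta$ and define $\kappa\in(0,\frac1{3d})$ by
\[
\frac1\alpha=1-\frac1{2d}+\frac{3\kappa}2.
\]
For $j\geq1$ put
\[
\omega_j=j^{-1-\kappa},\qquad\lambda_j=j^{-1/\alpha},\qquad\nu_j=\lambda_j^2/\omega_j=j^{-\frac1q-2\kappa},
\]
so that $\omega_j\leq\lambda_j\leq\nu_j$. A \emph{system} is a sequence $v=(v^j)_{j\geq1}$ of functions on $\R^d$. We view it as a function with values in the Hilbert space $\ell^2(\omega)$. Thus $|v|^2=\sum\omega_j|v^j|^2$, and norms of $v$ are understood accordingly. We define
\[
\rho[v,z]=\sum_j\lambda_jv^j\overline{z^j},\qquad\rho[v]=\rho[v,v],\qquad\sigma[v]=\sum_j\nu_j|v^j|^2.
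\]
The Cauchy--Schwarz inequality gives the basic factorization
\begin{equation}\label{factor}
|\rho[v,z]|\leq|v|\,\sigma[z]^{1/2}.
\end{equation}
For $m\in\{1,2,4,\dots\}$, we write $\rho^m$, $\rho_{<m}$ and $\rho_{\geq m}$ for the parts of the sum $\rho$ with $m\leq j<2m$, $j<m$ and $j\geq m$, respectively.

Let $\mathsf b(v)$ be the best constant in $\|\sum c_jv^j\|_2\leq\mathsf b(v)\|c\|_{\ell^2}$. Equivalently, $\mathsf b(v)^2$ is the operator norm of $\sum|v^j\rangle\langle v^j|$. We call $v$ a \emph{Bessel system} if $\mathsf b(v)\leq1$. Bessel systems satisfy $\|v^j\|_2\leq1$, hence $\|v\|_2\lesssim1$. They are preserved by contractions of $L^2$ and by weak limits.

\begin{lemma}\label{fixed}
Let $v$ be a Bessel system with Fourier support in a ball of radius $2k$, and let $\frac1{r_0}=\frac1q+\kappa$. Then
\[
\sum_j|v^j(x)|^2\lesssim k^d,\qquad\|\sigma[v]\|_q\lesssim k\|v\|_2^{2/q},\qquad\|\sigma[v]\|_{r_0}\lesssim k^{1-d\kappa}.
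\]
\end{lemma}
\begin{proof}
We have $v^j(x)=\langle v^j,\phi_x\rangle$ with $\|\phi_x\|_2^2\lesssim k^d$, so the first bound is Bessel's inequality. The function $\sum_{m\leq j<2m}|v^j|^2$ has integral $\lesssim\min\{m,m^{1+\kappa}\|v\|_2^2\}$. Interpolate between $L^1$ and $L^\infty$, multiply by $\nu_m$, and sum over dyadic $m$.
\end{proof}

\subsection{Strichartz estimates}
For a continuous $v:I\to L^2$, possibly Hilbert-space valued, set
\begin{gather*}
[v]_I^2=\sup_{\tau_0<\tau_1<\cdots}\sum_l\|e^{-i\tau_{l+1}\Delta}v(\tau_{l+1})-e^{-i\tau_l\Delta}v(\tau_l)\|_2^2,\\
\|v\|_{V_\Delta^2(I)}=\|v\|_{L_t^\infty L_x^2}+[v]_I,\qquad\|v\|_{\cS(I)}=\|v\|_{V_\Delta^2(I)}+\|v\|_{L_t^2L_x^{2^*,2}}.
\end{gather*}
When finite, $[v]_J^2$ is superadditive in $J$ and continuous in its endpoints \cite[Chapter 5]{FV}. Also $\|v\|_{\cS(I)}^2\lesssim\sum_J\|v\|_{\cS(J)}^2$ for every partition of $I$ into intervals $J$. The estimates of Keel and Tao \cite[Theorem 10.1]{KT} give, for $t_0\in I$,
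\begin{equation}\label{str}
\|v\|_{\cS(I)}\lesssim\|v(t_0)\|_2+\|(i\partial_t+\Delta)v\|_{L_t^1L_x^2+L_t^{4/3}L_x^{(2q)'}+L_t^2L_x^{2_*,2}}.
\end{equation}
Here the bound for $[v]_I$ follows by applying the dual homogeneous estimate on each $[\tau_l,\tau_{l+1}]$. Note that $\cS\subset L_t^4L_x^{2q}$.

By \cite[Theorem 1]{FLLS}, if $1+\frac2d\leq p<\infty$ and $\frac2p+\frac dr=d$, then
\begin{equation}\label{ons}
\|\rho_{e^{it\Delta}\gamma e^{-it\Delta}}\|_{L_t^pL_x^r}\lesssim\|\gamma\|_{\Sch^{2r/(r+1)}}\leq(\operatorname{Tr}\gamma)^{1-\frac1{dp}}\|\gamma\|^{\frac1{dp}}\qquad(\gamma\geq0).
\end{equation}
We transfer this inequality to $V_\Delta^2$ by the method of Christ and Kiselev \cite{CK}.

\begin{lemma}\label{transfer}
Let $p,r$ be as in \eqref{ons}, and let $F\in C(I;L^2(\R^d;\C^m))$ satisfy $\mathsf b(F(t))\leq1$ for all $t$. With the Euclidean norm on $\C^m$, and uniformly in $m$,
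\[
\big\||F|^2\big\|_{L_t^pL_x^r(I\times\R^d)}\lesssim\|F\|_{V_\Delta^2(I)}^{2-\frac2{dp}}.
\]
\end{lemma}
\begin{proof}
We may assume that $I$ is compact. It suffices to bound $\iint\psi|F|^2$ for $\psi>0$ with $\|\psi\|_{L_t^{p'}L_x^{r'}}=1$. For $l\geq0$, divide $I$ into $2^l$ intervals $J$ on which $\psi$ has norm $2^{-l/p'}$. On each $J$ let $F_l$ be the free wave that equals $F$ at the left endpoint of $J$, and put $F_{-1}=0$. Then $F_l(t)\to F(t)$ in $L^2$ for every $t$.

On an interval $J$ of generation $l$, the difference $F_l-F_{l-1}$ is a free wave with $\mathsf b\leq2$. Its $L^2$ norm $a_J$ satisfies $\sum_Ja_J^2\leq\|F\|_{V_\Delta^2}^2$. By \eqref{ons} and H\"older's inequality,
\[
\iint\psi|F_l-F_{l-1}|^2\lesssim2^{-l/p'}\sum_Ja_J^{2-\frac2{dp}}\leq2^{-l(\frac1{p'}-\frac1{dp})}\|F\|_{V_\Delta^2}^{2-\frac2{dp}}.
\]
Since $\frac1{p'}>\frac1{dp}$, the square roots are summable in $l$. Fatou's lemma concludes the proof.
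\end{proof}

Our scattering norm is $\|v\|_{Z(I)}:=\|\rho[v]\|_{L_t^2L_x^q(I\times\R^d)}^{1/2}$.

\begin{corollary}\label{cor}
Let $v\in C(I;L^2)$ take values in Bessel systems.
\begin{itemize}
\item[(i)] We have $\|\rho_{\geq m}[v]\|_{L_t^2L_x^q}\lesssim m^{-\kappa/2}\|v\|_{V_\Delta^2}^{2/\beta}$. By homogeneity, every system $z\in C(I;L^2)$ satisfies $\|z\|_Z\lesssim\|z\|_{V_\Delta^2}^{1/\beta}\sup_t\mathsf b(z(t))^{1-1/\beta}$.
\item[(ii)] If $\|v(t)\|_2\leq\eta$ on a measurable set $E\subset I$, then $\|\rho[v]\|_{L^2(E;L^q)}\lesssim\eta^{1/q}\|v\|_{V_\Delta^2(I)}$.
\item[(iii)] If each $v(t)$ has Fourier support in a ball of radius $2k$, then
\[
\|\rho^m[v]\|_{L_t^2L_x^s}\lesssim m^{-\frac1{2d}-\kappa}k^{1/2}\|v\|_{V_\Delta^2}.
\]
\end{itemize}
\end{corollary}
\begin{proof}
Let $F=(v^j)_{m\leq j<2m}$, so that $\|F\|_{V_\Delta^2}\lesssim m^{(1+\kappa)/2}\|v\|_{V_\Delta^2}$. Lemma \ref{transfer} with $p=2$ gives (i), because $-\frac1\alpha+\frac{1+\kappa}\beta\leq-\frac\kappa2$.

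For the other parts we use a splitting argument. Suppose that a function $f(t)$ satisfies $\|f\|_{L^2(J)}\leq\|v\|_{V_\Delta^2(J)}^{1+\delta}$ for all intervals $J\subset I$, where $\delta>0$. We claim that
\begin{equation}\label{split}
\|f\|_{L^2(E)}\lesssim\eta^\delta\|v\|_{V_\Delta^2(I)}.
\end{equation}
Indeed, if $J$ meets $E$ and $[v]_J\leq\eta$, then $\|v\|_{V_\Delta^2(J)}\leq3\eta$. This proves \eqref{split} if $[v]_I\leq\eta$. Otherwise we divide $I$ into at most $2[v]_I^2/\eta^2$ intervals with $[v]_J\leq\eta$ and sum the squares. Since $\frac2\beta=1+\frac1q$, (ii) follows from (i).

For (iii), take $p=2-\frac1d\geq1+\frac2d$ in Lemma \ref{transfer}; then $s=2r/p$. By Lemma \ref{fixed},
\[
\big\||F|^2\big\|_{L^2(J;L^s)}\leq\big\||F|^2\big\|_{L^p(J;L^r)}^{p/2}\big\||F|^2\big\|_{L^\infty}^{1/(2d)}\lesssim k^{1/2}\|F\|_{V_\Delta^2(J)}^{2/q}.
\]
Apply \eqref{split} to $F$, with $E=I$ and $\eta=m^{1/2}$. We obtain $\||F|^2\|_{L_t^2L_x^s}\lesssim m^{\frac1q+\frac\kappa2}k^{1/2}\|v\|_{V_\Delta^2}$. It remains to multiply by $\lambda_m$.
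\end{proof}

\subsection{A bilinear estimate}
In the next lemma, the mass of each factor appears pointwise in time. This feature will allow us to sum over frequencies.

\begin{lemma}\label{flux}
There is $c_0=c_0(d)>0$ with the following property. Let $v,z\in\cS([0,T])$ solve $(i\partial_t+\Delta)v=F$ and $(i\partial_t+\Delta)z=G$, with $F,G\in L_t^1L_x^2+L_t^2L_x^{2_*,2}$. Suppose that, for some $\xi(t)\in\R^d$ and $\xi_0\neq0$,
\[
\operatorname{supp}\widehat v(t)\subset B(\xi(t)+\xi_0,c_0|\xi_0|),\qquad\operatorname{supp}\widehat z(t)\subset B(\xi(t),c_0|\xi_0|).
\]
Then $\int_0^T\!\int(\Phi_\mu*|z|^2)|v|^2\,dx\,dt\lesssim\mu|\xi_0|^{-1}\mathcal E$ for all $\mu$, where
\[
\mathcal E=\sum_{t\in\{0,T\}}\|v(t)\|_2^2\|z(t)\|_2^2+\int_0^T\Big(\|z\|_2^2\big\||v||F|\big\|_1+\|v\|_2^2\big\||z||G|\big\|_1\Big)dt.
\]
\end{lemma}
\begin{proof}
Rotate so that $\xi_0=(|\xi_0|,0,\dots,0)$, and put
\[
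H(\tau)=\int_0^T\iint_{x_1-y_1=\tau}|v(t,x)|^2|z(t,y)|^2\,dt,\qquad H^*=\sup_\tau H(\tau),
\]
where the inner integral is taken in $x,y_2,\dots,y_d$. Bernstein's inequality shows that $H^*<\infty$. Differentiating $\iint_{x_1-y_1>\tau}|v(x)|^2|z(y)|^2$ in time, we find
\begin{equation}\label{fluxid}
\Big|\int_0^T\iint_{x_1-y_1=\tau}\big(\im\langle\partial_1v,v\rangle(x)|z(y)|^2-|v(x)|^2\im\langle\partial_1z,z\rangle(y)\big)dt\Big|\lesssim\mathcal E.
\end{equation}
By the support assumptions, there is a time-independent kernel $\Gamma\geq0$ with $\|\Gamma\|_1\lesssim c_0|\xi_0|$ and
\[
\big|-i\partial_1v-(\xi_1(t)+|\xi_0|)v\big|\leq\Gamma*|v|,\qquad\big|-i\partial_1z-\xi_1(t)z\big|\leq\Gamma*|z|.
\]
The terms containing $\xi_1(t)$ cancel in \eqref{fluxid}. Using $2|v(x)||v(x-x')|\leq|v(x)|^2+|v(x-x')|^2$, and likewise for $z$, we get
\[
|\xi_0|H(\tau)\leq C\mathcal E+2\|\Gamma\|_1H^*.
\]
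Thus $H^*\lesssim\mathcal E/|\xi_0|$ if $c_0$ is small. Finally $\Phi_\mu(x)\leq\mu^2\langle\mu x_1\rangle^{-2}$, so the integral in the statement is $\lesssim\mu H^*$.
\end{proof}

\subsection{Local theory}
We shall study the system
\begin{equation}\label{sys}
(i\partial_t+\Delta)u=Wu,\qquad W=V*\rho[u],\qquad V\in\cV.
\end{equation}
A \emph{solution} is a function $u(t)=U_W(t,t_0)u_0$, where $u_0$ is a Bessel system, $W=V*\rho[u]$, and the $Z$ norm of $u$ is finite on compact intervals. Then $u(t)$ is a Bessel system and $\|u(t)\|_2$ is conserved. In this subsection $\|W\|$ denotes the $L_t^2L_x^d$ norm.

By unitarity and \eqref{str}, we have $\|U_Wf\|_\cS\lesssim(1+\|W\|)\|f\|_2$. If $\|W\|<\infty$ on a half-line, then $e^{-it\Delta}U_W(t,t_0)$ converges there in operator norm as $|t|\to\infty$. We may therefore allow $t_0=\pm\infty$, in which case $u_0=\lim e^{-it\Delta}u(t)$. By subdividing the time interval, we see that \eqref{str} holds for $i\partial_t+\Delta-W$, with a constant depending on $\|W\|$. Hence $\|(U_W-U_{\widetilde W})f\|_\cS\leq C(\|\widetilde W\|)\|W-\widetilde W\|\|f\|_2$. This applies to every linear combination of the $u_0^j$, so Corollary \ref{cor}(i) gives
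\begin{equation}\label{diff}
\|U_Wu_0-U_{\widetilde W}u_0\|_{\cS\cap Z}\leq C(\|\widetilde W\|)\|W-\widetilde W\|.
\end{equation}
Solutions correspond to fixed points of $\cT(W):=V*\rho[U_W(\cdot,t_0)u_0]$.

\begin{proposition}\label{local}
Let $u_0$ be a Bessel system and $t_0\in[-\infty,\infty]$.
\begin{itemize}
\item[(i)] There is a unique maximal solution. Its $Z$ norm is infinite near any finite endpoint of its lifespan. If the free evolution of $u_0$ has sufficiently small norm in $Z(I)$, where $I\ni t_0$, then $u$ exists on $I$ and $\|u\|_{Z(I)}\leq1$.
\item[(ii)] Let $\widetilde W$ be a real potential on $I\ni t_0$ with $\|\widetilde W\|\leq B$ and $\|\cT(\widetilde W)-\widetilde W\|\leq\eps\leq\eps_0(B)$. Then $u$ exists on $I$ and $\|W-\widetilde W\|\leq C(B)\eps$.
\item[(iii)] Suppose that $\|u\|_{Z(I)}<\infty$. If $V_n\to V$ in $\cV$ and Bessel systems $u_{0,n}$ converge to $u_0$ in $L^2$, then the corresponding solutions exist on $I$ for large $n$ and converge to $u$ in $\cS(I)\cap Z(I)$.
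\end{itemize}
\end{proposition}
\begin{proof}
Let $\widetilde u=U_{\widetilde W}u_0$ with $\|\widetilde W\|\leq B$, and let $\delta(t)$ be the norm of $W-\widetilde W$ on $[t_0,t]$. For $J\subset[t_0,t]$, \eqref{Vmap} and \eqref{diff} give
\begin{equation}\label{contr}
\|\cT(W)-\cT(\widetilde W)\|_{L^2(J;L^d)}\leq C_B\big(\|\widetilde u\|_{Z(J)}+\delta(t)\big)\delta(t).
\end{equation}
The same holds backward in time. If the free evolution has $Z$ norm at most $\delta_0\ll1$, then $\cT$ is a contraction on $\{\|W\|\leq\delta_0\}$. Uniqueness follows from \eqref{contr} on short intervals. If the $Z$ norm is finite up to a finite endpoint, then $u$ has a limit there and can be continued. This proves (i).

For (ii), Corollary \ref{cor}(i) gives $\|\widetilde u\|_Z\lesssim_B1$. Divide $I$ into $O_B(1)$ intervals $[\tau_l,\tau_{l+1}]$ on which $C_B\|\widetilde u\|_Z\leq\frac14$. On such an interval
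\[
\delta(t)\leq\delta(\tau_l)+\eps+\tfrac14\delta(t)+C_B\delta(t)^2.
\]
For small $\eps$, a continuity argument yields $\delta(\tau_{l+1})\leq2(\delta(\tau_l)+\eps)$, and we iterate. Part (iii) follows from (ii) with $\widetilde W=V*\rho[u]$, together with Corollary \ref{cor}(i) and \eqref{diff}.
\end{proof}

\subsection{Profile decomposition}
Let $G$ be the group of transformations
\[
g_{\theta,\xi,x_0,N}v(x)=e^{i\theta}e^{ix\cdot\xi}N^{d/2}v(N(x-x_0)),\qquad g_{\theta,\xi,x_0,N}V=N^2V(N\cdot).
\]
If $u$ solves \eqref{sys} with data $(V,u_0)$, then the solution $T_gu$ with data $(gV,gu_0)$ is obtained from $u$ by scaling, translation and a Galilean boost. It has the same $Z$ norm.

\begin{proposition}\label{profile}
Any sequence of Bessel systems has a subsequence of the form
\[
u_{0,n}=\sum_{a=1}^Ag_n^ae^{it_n^a\Delta}\phi^a+r_n^A\qquad(A\geq1),
\]
where the $\phi^a$ are Bessel systems, possibly zero, $g_n^a\in G$, and $t_n^a\equiv0$ or $t_n^a\to\pm\infty$. Moreover,
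\[
\|u_{0,n}\|_2^2=\sum_{a\leq A}\|\phi^a\|_2^2+\|r_n^A\|_2^2+o(1),\qquad\lim_{A\to\infty}\limsup_{n\to\infty}\|e^{it\Delta}r_n^A\|_{L_t^4L_x^{2q}}=0.
\]
The frames are orthogonal: $e^{-it_n^a\Delta}(g_n^a)^{-1}g_n^be^{it_n^b\Delta}\rightharpoonup0$ for $a\neq b$.
\end{proposition}
\begin{proof}
The scalar statement \cite{BV,KV} is proved by iterating the inverse Strichartz inequality, which reads as follows. If $\|f_n\|_2\leq2$ and $\|e^{it\Delta}f_n\|_{L_{t,x}^{2(d+2)/d}}\geq\eps$, then for suitable $g_n,t_n$ a subsequence of $e^{-it_n\Delta}g_n^{-1}f_n$ has a weak limit of norm at least $c(\eps)$.

We run the same iteration, taking the weak limit of the whole system in each frame. The decoupling of norms holds in each component, so $\limsup_n\|(r_n^A)^j\|_2\leq1$ for all $j$ and $A$. As $\omega$ is summable, if $e^{it\Delta}r_n^A$ has norm at least $\eps$, then some component of index $j\leq j(\eps)$ has norm $\gtrsim\eps$ along a subsequence. The scalar inequality therefore supplies the next frame. The $L_t^4L_x^{2q}$ bound follows by interpolation with $L_t^\infty L_x^2$. By orthogonality, $\phi^a$ is the weak limit of $e^{-it_n^a\Delta}(g_n^a)^{-1}u_{0,n}$, so it is a Bessel system.
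\end{proof}

\section{Reduction to the almost-periodic solution}\label{reduce}
Theorem \ref{main} is a consequence of the following a priori bound.

\begin{theorem}\label{apriori}
There is $C=C(d,\alpha,\cV)$ such that $\|u\|_{Z(I)}\leq C$ for every solution $u$ of \eqref{sys} on an interval $I$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{apriori}]
If $\alpha=1$, we use the weights associated with a slightly larger exponent. Let $\|\gamma_0\|_{\Sch^\alpha}\leq A$. The eigenvalues of $\gamma_0$, in decreasing order, satisfy $\mu_j\leq A\lambda_j$. Thus $u_0^j=(\mu_j/A\lambda_j)^{1/2}\phi_j$ is a Bessel system. The formula $\gamma=A\sum\lambda_j|u^j\rangle\langle u^j|$ identifies solutions of \eqref{H} with solutions of \eqref{sys} for the interaction $AV$. Global existence, uniqueness and \eqref{bound} follow.

Since $W\in L_t^2L_x^d(\R\times\R^d)$, the operators $e^{-it\Delta}U_W(t,0)$ converge in norm as $t\to\pm\infty$. This gives scattering in $\Sch^\alpha$. Solving from $t_0=\pm\infty$ shows that the maps $\gamma_0\mapsto\gamma_\pm$ are bijections.

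For a second datum $\gamma_0'$, apply Proposition \ref{local}(ii) with $\widetilde W=W$. The error is pointwise at most $V*\rho_{U_W|\gamma_0-\gamma_0'|U_W^*}$. By Corollary \ref{cor}(i), its norm is $\lesssim_A\|\gamma_0-\gamma_0'\|_{\Sch^\alpha}$. The two potentials, and hence the two propagators in operator norm, differ by at most a multiple of this quantity when it is small. This proves the Lipschitz bound.
\end{proof}

\begin{theorem}[Reduction to almost-periodic solutions]\label{ap}
Suppose that Theorem \ref{apriori} fails. Then there are $V\in\cV$, a nonzero solution $u$ on $[0,\infty)$, a partition of $[0,\infty)$ into intervals $J_l=[t_l,t_{l+1})$, and parameters $0<N_l\lesssim1$, $\xi_l\in\R^d$ with the following properties.
\begin{itemize}
\item[(i)] $\|u\|_{Z(J_l)}=1$, $|J_l|\sim N_l^{-2}$ and $|\xi_{l+1}-\xi_l|\lesssim N_l$.
\item[(ii)] Let $N(t)=N_l$ on $J_l$, and let $\xi(t)$ be piecewise linear with $\xi(t_l)=\xi_l$. For some function $x(t)$, the set $\{g_{0,\xi(t),x(t),N(t)}^{-1}u(t):t\geq0\}$ is precompact in $L^2$.
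\end{itemize}
In particular $|\xi'(t)|\lesssim N(t)^3$.
\end{theorem}

\begin{proof}
Let $\Lambda(E)$ be the supremum of the $Z$ norms of all solutions with $\|u\|_2\leq E$, over all $V\in\cV$. By Corollary \ref{cor}(i) and Proposition \ref{local}(i), it is finite for small $E$. Hence $E_c:=\sup\{E:\Lambda(E)<\infty\}$ lies in $(0,\infty)$.

\emph{Step 1: compactness.} Let $u_n$ be solutions with interactions $V_n$. Suppose that $\limsup\|u_n\|_2\leq E_c$, and that their $Z$ norms on both sides of $t=0$ tend to infinity. We claim that a subsequence of $(V_n,u_n(0))$ converges modulo $G$.

Apply Proposition \ref{profile} to $u_n(0)$, and arrange that $(g_n^a)^{-1}V_n\to V^a$. Suppose first that $\|\phi^a\|_2<E_c$ for all $a$. Let $v^a$ be the solution with interaction $V^a$ and datum $\phi^a$ at time $\lim t_n^a$. It is global, and $\|v^a\|_\cS\lesssim\|\phi^a\|_2$ uniformly in $a$. Put
\[
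v_n^a=T_{g_n^a}[v^a(\cdot+t_n^a)],\quad W_n^a=(g_n^aV^a)*\rho[v_n^a],\quad\widetilde W_n=\sum_{a\leq A}W_n^a,\quad\widetilde u_n=U_{\widetilde W_n}(\cdot,0)u_n(0).
\]
Approximate the profiles by functions in $C_c^\infty(\R\times\R^d)$. Orthogonality of the frames then shows, as in \cite{TVZ}, that for $a\neq b$
\begin{equation}\label{orth}
\|W_n^aW_n^b\|_{L_t^1L_x^{d/2}}+\|W_n^av_n^b\|_{L_t^{4/3}L_x^{(2q)'}}+\big\||v_n^a||v_n^b|\big\|_{L_t^2L_x^q}\to0.
\end{equation}
Expanding the square and using Corollary \ref{cor}(i), we obtain, uniformly in $A$,
\begin{equation}\label{proftail}
\limsup_n\Big\|\sum_{a\leq A}(g_n^aV^a)*\rho_{\geq m}[v_n^a]\Big\|_{L_t^2L_x^d}^2\lesssim m^{-\kappa}\sum_a\|\phi^a\|_2^{4/\beta}\lesssim m^{-\kappa}.
\end{equation}
The case $m=1$ bounds $\widetilde W_n$ in $L_t^2L_x^d$, and hence $\widetilde u_n$ in $\cS$, for large $n$ and uniformly in $A$.

The difference $e_n=\widetilde u_n-\sum_{a\leq A}v_n^a-e^{it\Delta}r_n^A$ satisfies $e_n(0)\to0$ and
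\[
(i\partial_t+\Delta-\widetilde W_n)e_n=\sum_{a\neq b}W_n^av_n^b+\widetilde W_ne^{it\Delta}r_n^A.
\]
Therefore $\widetilde u_n-\sum v_n^a\to0$ in $L_t^4L_x^{2q}$ as $n\to\infty$ and then $A\to\infty$. For fixed $m$, \eqref{orth} and the convergence of the interactions imply that
\[
V_n*\rho_{<m}[\widetilde u_n]-\sum_{a\leq A}(g_n^aV^a)*\rho_{<m}[v_n^a]\to0\quad\text{in }L_t^2L_x^d
\]
in the same limit. The parts with $j\geq m$ are $O(m^{-\kappa/2})$, by Corollary \ref{cor}(i) and \eqref{proftail}. Thus $V_n*\rho[\widetilde u_n]-\widetilde W_n\to0$. Proposition \ref{local}(ii) now bounds $\|u_n\|_Z$, a contradiction.

Consequently there is a single profile, of norm $E_c$, and $r_n^1\to0$ in $L^2$. If $t_n^1\to\pm\infty$, then $\|e^{it\Delta}u_n(0)\|_{Z(\R_\pm)}\to0$, contrary to Proposition \ref{local}(i). Hence $t_n^1\equiv0$, and the claim follows.

\emph{Step 2: the parameters.} Let $\cK$ be the set of pairs $(V,u_0)$ with $\|u_0\|_2=E_c$ whose maximal solution has infinite $Z$ norm in both time directions. By the definition of $E_c$ and a translation in time, there is a sequence as in Step 1. Its limit lies in $\cK$ by Proposition \ref{local}(iii). The same two facts show that $\cK$ is closed, and sequentially compact modulo $G$. So for large $C_0$, every orbit in $\cK$ meets the set $\cK_0\subset\cK$ defined by
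\begin{equation}\label{normal}
\|u_0\|_{L^2(|x|>C_0)}+\|\widehat u_0\|_{L^2(|\xi|>C_0)}\leq E_c/4.
\end{equation}
If $v$ ranges over a compact set of systems of norm $E_c$ and $gv$ satisfies \eqref{normal}, then $g$ stays in a compact subset of $G$. Indeed, $gv\rightharpoonup0$ as $g\to\infty$, while $1_{|x|\leq C_0}1_{|\nabla|\leq C_0}$ is compact on each component. In particular $\cK_0$ is compact.

Take a solution with data in $\cK$. Divide its lifespan at times $t_l$, $l\in\mathbb Z$, into intervals of unit $Z$ norm, with $t_0=0$. Choose $g_l$, with parameters $N_l$ and $\xi_l$, such that $g_l^{-1}(V,u(t_l))\in\cK_0$. By Proposition \ref{local}(iii), the time at which the $Z$ norm reaches $1$ is continuous on $\cK_0$, and the values of the solutions up to that time form a compact set. Together with the previous paragraph, this gives (i) and (ii).

\emph{Step 3: the bound on $N_l$.} If $(N_l)_{l\geq0}$ is unbounded, choose $l_n\to\infty$ with $N_l\leq N_{l_n}$ for $0\leq l\leq l_n$. A subsequence of $g_{l_n}^{-1}(V,u(t_{l_n}))$ converges in $\cK_0$. By Proposition \ref{local}(iii) and a diagonal argument, the solution with the limiting data admits parameters with $N_l\leq1$ for all $l\leq0$. We replace $u$ by the time reversal of this solution. In either case $|J_l|\gtrsim1$ for $l\geq0$, so the solution exists on $[0,\infty)$.
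\end{proof}

\section{Long time Strichartz estimate}\label{long}
From now on $u$ is the solution of Theorem \ref{ap}, $W=V*\rho[u]$, and implicit constants may depend on $u$. Let $I=[0,T]$, where $T$ is one of the $t_l$, and let
\[
K=\int_IN(t)^3\,dt\sim\sum_{J_l\subset I}N_l.
\]
Spacetime norms are taken over $I$ unless otherwise indicated.

\begin{definition}[Moving projections]
Let $Q_{\leq M}=\varphi\big((-i\nabla-\xi(t))/M\big)$, $Q_{>M}=1-Q_{\leq M}$ and $Q_M=Q_{\leq M}-Q_{\leq M/2}$. We write $u_{\leq M}$, $u_{>M}$, $u_M$ for the corresponding pieces of $u$, and we set
\[
e_M(t)^2=\int_{\frac M4\leq|\zeta-\xi(t)|\leq4M}|\widehat u(t,\zeta)|^2d\zeta,\qquad\eps_M(t)^2=\int\min\Big\{1,\frac{|\zeta-\xi(t)|}M\Big\}|\widehat u(t,\zeta)|^2d\zeta.
\]
\end{definition}

As $M$ increases, $\eps_M$ decreases and $M\eps_M^2$ increases. Moreover,
\begin{equation}\label{eps}
\|u_{>M}\|_2\leq\eps_M,\qquad\sum_k\min\{1,k/M\}e_k^2\lesssim\eps_M^2,\qquad\sum_ke_k^2\lesssim1.
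\end{equation}
By precompactness, for each $\eta>0$ there is $C(\eta)\geq1$ such that
\begin{equation}\label{small}
\eps_M(t)\leq\eta\quad\text{whenever }M\geq C(\eta)N(t).
\end{equation}
Since $N\lesssim1$, we have $\bar\eps_M:=\sup_{t\geq0}\eps_M(t)\to0$ as $M\to\infty$.

\begin{definition}[Long-time Strichartz norm]
Put
\[
f_M=\|Q_{>M}(Wu)\|_{L_t^2L_x^{2_*,2}},\qquad y_M=\|u_{>M}\|_{\cS(I)}+f_M,\qquad Y_L^2=\sum_{M\leq L}My_M^2.
\]
We also use $h_M(t)=\|u_{>M}(t)\|_{2^*,2}+\|Q_{>M}(Wu)(t)\|_{2_*,2}$, which satisfies $\|h_M\|_{L^2(I)}\leq y_M$.
\end{definition}

\begin{theorem}\label{ltse}
Uniformly in $T$ and $L$, we have $Y_L^2\lesssim K+L\bar\eps_L^2$.
\end{theorem}

The proof rests on three lemmas. The first accounts for the motion of the frequency center.

\begin{lemma}\label{linear}
We have $Y_L^2\lesssim K+L\bar\eps_L^2+\sum_{M\leq L}Mf_M^2<\infty$.
\end{lemma}
\begin{proof}
Suppose that $(i\partial_t+\Delta)v=F+G$ on $I$, where $\|v(t)\|_2\leq e(t)$ and $\|G(t)\|_2\leq\theta(t)e(t)$ for some integrable $\theta\geq0$. We claim that
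\begin{equation}\label{moving}
\|v\|_{\cS(I)}^2\lesssim\|v(T)\|_2^2+\|F\|_{L_t^2L_x^{2_*,2}}^2+\int_I\theta e^2dt.
\end{equation}
Divide $I$ into intervals $J$ with $\int_J\theta=1$, followed by a last one with $\int_J\theta\leq1$. On each of them $\|G\|_{L_t^1L_x^2}^2\leq\int_J\theta e^2$. Every interval but the last contains a time at which $\|v\|_2^2\leq\int_J\theta e^2$. Apply \eqref{str} from that time, or from $T$ on the last interval, and sum the squares. This proves \eqref{moving}.

For $v=u_k$ we have $G=i(\partial_tQ_k)u$ and $F=Q_kQ_{>k/4}(Wu)$. So we may take $e=e_k$ and $\theta=CN^3/k$. For $v=u_{>L}$ we take $e=\eps_L$ and $\theta=CN^3/L$. By \eqref{eps},
\[
\sum_{k\leq L}k\|u_k\|_\cS^2+L\|u_{>L}\|_\cS^2\lesssim L\bar\eps_L^2+\sum_{M\leq L}Mf_M^2+K.
\]
Since $u_{>M}=\sum_{M<k\leq L}u_k+u_{>L}$, Schur's test gives the stated inequality. Finiteness holds because $f_M\lesssim\|W\|_{L_t^2L_x^d}$.
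\end{proof}

We split the mean field according to the frequency of its source:
\[
W_R^\lo=V*\rho[u_{\leq R}],\qquad W_R^\hi=W-W_R^\lo.
\]
The function $W_R^\lo$ has Fourier support in $\{|\zeta|\leq4R\}$.

\begin{lemma}\label{high}
We have $\|\sigma[u_{\leq R}(t)]\|_q\lesssim R\,\eps_R(t)^{2/q}$. If $\eps_R\leq\eta$ on $E\subset I$, then
\[
\|W_R^\hi\|_{L^2(E;L^d)}+R^{-1/2}\|\nabla P_{\leq R}W_R^\hi\|_{L^2(E;\dot H^{(d-3)/2})}\lesssim\eta^{1/q}(y_R+y_{R/4}).
\]
\end{lemma}
\begin{proof}
For $k\leq R$ we have $e_k\lesssim(R/k)^{1/2}\eps_R$. As $q>1$, Lemma \ref{fixed} gives
\[
\|\sigma[u_{\leq R}]\|_q^{1/2}\lesssim\sum_{k\leq R}k^{1/2}e_k^{1/q}\lesssim R^{1/2}\eps_R^{1/q}.
\]
Now write $\rho[u]-\rho[u_{\leq R}]=\rho'+\rho''$ with $\rho''=2\re\rho[u_{>R},u_{\leq R/4}]$. Then $|\rho'|\lesssim\rho[u_{>R}]+\rho[u_{>R/4}]$, and Corollary \ref{cor}(ii) yields
\[
\|\rho'\|_{L^2(E;L^q)}\lesssim\eta^{1/q}(y_R+y_{R/4}).
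\]
Since $\frac1s=\frac1{2^*}+\frac1{2q}$, the factorization \eqref{factor} yields
\[
\|\rho''\|_{L^2(E;L^s)}\lesssim R^{1/2}\eta^{1/q}y_R.
\]
The Fourier transform of $\rho''$ vanishes for $|\zeta|<R/2$. We conclude by \eqref{Vmap}, \eqref{Vhigh} and Bernstein's inequality $\|P_{\leq R}\rho'\|_s\lesssim R^{1/2}\|\rho'\|_q$.
\end{proof}

Fix a dyadic $c\leq\min\{c_0/8,1/16\}$, and put $\widetilde e_M^{\,2}=\sum_{M'\geq M/2}(M/M')^{1/2}e_{M'}^2$. Then
\begin{equation}\label{etilde}
\sum_M\widetilde e_M^{\,2}\lesssim1,\qquad\sum_{M\geq k}\widetilde e_M^{\,2}\lesssim\eps_k^2,\qquad\widetilde e_M\lesssim\|u_{>M/16}\|_2.
\end{equation}

\begin{lemma}[Bilinear estimate for the low-frequency field]\label{low}
For every $M$,
\begin{align*}
M\|W_{cM}^\lo u_{>M/4}\|_{L_t^2L_x^{2_*,2}}^2\lesssim{}&M\bar\eps_M^2\big(\widetilde e_M(0)^2+\widetilde e_M(T)^2\big)\\
&+\int_I\Big(M\eps_M^2h_{M/8}^2+\widetilde e_M^{\,2}\sum_{k\leq M}kh_k^2+\widetilde e_M^{\,2}N^3\Big)dt.
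\end{align*}
\end{lemma}

We first deduce the theorem from this lemma.

\begin{proof}[Proof of Theorem \ref{ltse}]
Let $0<\eta<1$ and $E_M=\{t\in I:M\geq C(\eta)N(t)\}$. On each $J_l$ we have $\|W\|_{L_t^2L_x^d}\lesssim1$, hence $\|h_M\|_{L^2(J_l)}\lesssim1$. Therefore
\begin{equation}\label{bad}
\sum_MM\int_{I\setminus E_M}h_M^2\,dt\lesssim\sum_{J_l\subset I}\ \sum_{M<C(\eta)N_l}M\lesssim C(\eta)K.
\end{equation}
The Fourier supports show that
\begin{equation}\label{para}
Q_{>M}(Wu)=Q_{>M}(W_{cM}^\hi u)+Q_{>M}(W_{cM}^\lo u_{>M/4}).
\end{equation}
On $E_M$ we have $\eps_{cM}\lesssim\eta$. We estimate the first term there by Lemma \ref{high} and the bound $\|u\|_2\lesssim1$. This gives
\[
\sum_{M\leq L}Mf_M^2\lesssim C(\eta)K+\eta^{2/q}Y_L^2+\sum_{M\leq L}M\|W_{cM}^\lo u_{>M/4}\|_{L_t^2L_x^{2_*,2}}^2.
\]
By Lemma \ref{low}, \eqref{etilde}, \eqref{small} and \eqref{bad}, the last sum is
\[
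\lesssim L\bar\eps_L^2+K+\int_I\sum_{k\leq L}k\eps_k^2h_k^2\,dt\lesssim L\bar\eps_L^2+C(\eta)K+\eta^2Y_L^2.
\]
Insert these bounds into Lemma \ref{linear} and choose $\eta$ small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{low}]
We decompose both the density and the kernel:
\[
W_{cM}^\lo=\sum_{k\leq cM}\sum_{\mu\leq4k}P_\mu V*\re\rho[u_k,u_{\leq k}+u_{\leq k/2}].
\]
Let $\sigma_k=\sigma[u_{\leq k}+u_{\leq k/2}]$. By \eqref{Phi}, \eqref{factor} and the Cauchy--Schwarz inequality, $|W_{cM}^\lo|^2\lesssim\mathcal A\mathcal B$, where
\[
\mathcal A=\sum_{k\leq cM}\sum_{\mu\leq4k}\Big(\frac k\mu\Big)^{1-\kappa}\Phi_\mu*|u_k|^2,\qquad\mathcal B=\sum_\mu\mathcal B_\mu,\quad\mathcal B_\mu=\Phi_\mu*\sum_{k\geq\mu/4}\Big(\frac\mu k\Big)^{1-\kappa}\sigma_k.
\]

\emph{Estimate of $\mathcal B$.} By Lemma \ref{fixed}, the inner sum in $\mathcal B_\mu$ has $L^{r_0}$ norm $\lesssim\mu^{1-d\kappa}=\mu^{d/r_0'}$. Hence
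\[
\|\mathcal B_\mu\|_\infty\lesssim\mu^2,\qquad\|\mathcal B_\mu\|_{r_0}\lesssim\mu^{2-d/r_0}.
\]
The last exponent is negative, since $r_0<q\leq d/2$. Given $\tau>0$, the terms with $\mu\ll\tau^{1/2}$ add up to at most $\tau/2$. The sum of the others has $L^{r_0}$ norm $\lesssim\tau^{1-d/(2r_0)}$. Chebyshev's inequality gives $|\{\mathcal B>\tau\}|\lesssim\tau^{-d/2}$. Thus $\|\mathcal B^{1/2}\|_{d,\infty}\lesssim1$ uniformly in time. By H\"older's inequality in Lorentz spaces and the Cauchy--Schwarz inequality in $M'$,
\begin{equation}\label{toA}
\|W_{cM}^\lo u_{>M/4}\|_{L_t^2L_x^{2_*,2}}^2\lesssim\int_I\!\int\mathcal A|u_{>M/4}|^2\lesssim\sum_{M'\geq M/2}\Big(\frac{M'}M\Big)^{1/2}\int_I\!\int\mathcal A|u_{M'}|^2.
\end{equation}

\emph{Estimate of $\mathcal A$.} By a partition of unity, $u_{M'}$ is a sum of $O(1)$ functions
\[
v=\chi\big((-i\nabla-\xi(t))/M'\big)u,
\]
where $\chi$ is supported in $\{\frac12\leq|\zeta|\leq2\}\cap B(\zeta_0,c_0|\zeta_0|)$ for some $\frac12\leq|\zeta_0|\leq2$. For $k\leq cM$, Lemma \ref{flux} applies to $v$ and $z=u_k$, with $\xi_0=M'\zeta_0$. Each forcing term is the sum of a projection of $Wu$ and the time derivative of the projection applied to $u$. Hence
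\[
\big\||v||F|\big\|_1\lesssim h_{M/8}^2+\frac{N^3}{M'}e_{M'}^2,\qquad\big\||z||G|\big\|_1\lesssim h_{k/4}^2+\frac{N^3}ke_k^2.
\]
Since $\sum_{\mu\leq4k}(k/\mu)^{1-\kappa}\mu\lesssim k$, we obtain
\[
\int_I\!\int\mathcal A|u_{M'}|^2\lesssim\sum_{k\leq cM}\frac k{M'}\Big[\sum_{t\in\{0,T\}}e_k^2e_{M'}^2+\int_I\Big(e_k^2h_{M/8}^2+e_{M'}^2h_{k/4}^2+\frac{N^3}ke_k^2e_{M'}^2\Big)dt\Big].
\]
Insert this into \eqref{toA}, multiply by $M$, and use \eqref{eps}.
\end{proof}

We now draw two consequences. The first shows that orbitals of large index contribute little to the density, even on long intervals.

\begin{proposition}[Tail estimate]\label{tail}
For all dyadic $m\geq1$, we have $\|\rho^m[u_{\leq L}]\|_{X(I)}\lesssim m^{-\frac1{2d}}Y_L$.
\end{proposition}
\begin{proof}
Let $b_k=k^{1/2}\|u_k\|_\cS$ for $k\leq L$. Then $\sum b_k^2\lesssim Y_L^2$, because $u_k=u_{>k/2}-u_{>k}$. For $k'\leq k\leq L$, put
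\[
\Theta(\mu,k,k')=\|P_\mu\rho^m[u_k,u_{k'}]\|_{L_t^2L_x^s}.
\]
This vanishes unless $\mu\leq8k$. The Cauchy--Schwarz inequality and Corollary \ref{cor}(iii) give
\[
\Theta\lesssim m^{-\frac1{2d}-\kappa}(b_k+b_{k'}).
\]
On the other hand, $|\rho^m[u_k,u_{k'}]|\lesssim m|u_k||u_{k'}|$. Place $u_k$ in $L_t^2L_x^{2^*}$. Then apply Bernstein's inequality either to $P_\mu$, from $L^q$ to $L^s$, or to $u_{k'}$, from $L^2$ to $L^{2q}$. This gives
\[
\Theta\lesssim m\big(\min\{\mu,k'\}/k\big)^{1/2}b_k.
\]
We take the geometric mean of the two bounds, with weight $\kappa/2$ on the second:
\[
\Theta\lesssim m^{-\frac1{2d}}(\mu/k)^{\kappa/8}(k'/k)^{\kappa/8}(b_k+b_{k'}).
\]
By orthogonality in $\mu$ and Sobolev embedding,
\[
\|\rho^m[u_{\leq L}]\|_X^2\lesssim\sum_\mu\Big(\sum_{k'\leq k}\Theta(\mu,k,k')\Big)^2.
\]
Minkowski's inequality in the ratios $k/\mu$ and $k/k'$ completes the proof.
\end{proof}

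The second consequence concerns the equation satisfied by the truncated solution.

\begin{proposition}[Frequency truncation error]\label{error}
Suppose that $\int_0^\infty N^3dt=\infty$. Choose $L$ with $K\leq L<2K$, and let $o(1)$ refer to the limit $T\to\infty$. Then $w=u_{\leq L}$ satisfies
\[
(i\partial_t+\Delta)w=\widetilde Ww+\cN_1+\cN_2,\qquad\widetilde W=V*\rho[w]+P_{\leq L}W_L^\hi,
\]
where $\widehat\cN_2(t)$ is supported in $\{|\zeta-\xi(t)|\geq L/32\}$ and
\[
\|\cN_1\|_{L_t^1L_x^2}+\|\cN_2\|_{L_t^2L_x^{2_*}}+K^{-1/2}\|\nabla P_{\leq L}W_L^\hi\|_{L_t^2\dot H_x^{(d-3)/2}}=o(1).
\]
\end{proposition}
\begin{proof}
Theorem \ref{ltse} gives $Y_L^2\lesssim K$, so $y_M\lesssim1$ for $L/256\leq M\leq L$. Let $R=L/16$. By Lemma \ref{high} with $E=I$, both $W_L^\hi$ and $W_{R/4}^\hi$ are $o(1)$ in $L_t^2L_x^d$, and the bound for $\nabla P_{\leq L}W_L^\hi$ holds. Put
\[
W_1=P_{\leq R}W=W_{R/4}^\lo+P_{\leq R}W_{R/4}^\hi,\qquad W_2=P_{>R}W_{R/4}^\hi,\qquad W_3=W_2-P_{>L}W_L^\hi.
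\]
Then $W=W_1+W_2$ and $\widetilde W=W_1+W_3$, so the total error equals
\[
i(\partial_tQ_{\leq L})u+Q_{\leq L}(W_2u)-W_3w+[Q_{\leq L},W_1]u.
\]
The first term has $L_t^1L_x^2$ norm $\lesssim KL^{-1}\bar\eps_L=o(1)$, and we put it in $\cN_1$.

The potentials $W_2$ and $W_3$ are $o(1)$ in $L_t^2L_x^d$ and have Fourier support in $\{|\zeta|\geq R\}$. In the second and third terms, split $u=u_{>R/4}+u_{\leq R/4}$. The first piece is bounded in $L_t^2L_x^{2^*}$, so its contribution belongs to $\cN_1$. The second is bounded in $L_t^\infty L_x^2$ and produces frequencies $|\zeta-\xi(t)|\geq R/2$, so its contribution belongs to $\cN_2$.

Since $W_1$ has Fourier support in $\{|\zeta|\leq L/8\}$, the last term equals $[Q_{\leq L},W_1]u_{>L/4}$ and has the support required of $\cN_2$. The part coming from $P_{\leq R}W_{R/4}^\hi$ is $o(1)$ in $L_t^2L_x^{2_*}$. For the other part we use the kernel of $Q_{\leq L}$, the fundamental theorem of calculus, \eqref{Vmap} and Lemma \ref{high}:
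\[
\|[Q_{\leq L},W_{R/4}^\lo]u_{>L/4}\|_{L_t^2L_x^{2_*}}\lesssim L^{-1}\|\nabla W_{R/4}^\lo\|_{L_t^\infty L_x^{d/2}}\,y_{L/4}\lesssim\bar\eps_L^{2/q}.\qedhere
\]
\end{proof}

\section{No rapid frequency cascade case}\label{cascade}
In this section $K=\int_0^\infty N^3dt<\infty$, and $f_M$, $y_M$, $Y_L$ denote the suprema over $T$ of the quantities in Section \ref{long}. We have $N(t)\to0$, and $\xi(t)$ converges as $t\to\infty$. After a Galilean transformation, we may assume that $\xi(t)\to0$. As in \cite{D1}, we begin by gaining regularity.

\begin{lemma}\label{regular}
For every $A>0$, we have $y_M=O(M^{-A})$ as $M\to\infty$. In particular $Y_\infty<\infty$, $u\in L_t^\infty H_x^A$, and $(\nabla-i\xi(t))u\in L_t^2L_x^{2^*}$ on $[0,\infty)$.
\end{lemma}
\begin{proof}
By Theorem \ref{ltse}, $Y_M$ is finite and $Y_M^2=o(M)$. Let $y_M^*=\max\{y_k:cM/4\leq k\leq M/2\}$. From \eqref{para}, Lemmas \ref{high} and \ref{low}, and the last bound in \eqref{etilde}, we get
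\[
f_M^2\lesssim\Big(\bar\eps_M^{2/q}+\frac{Y_M^2+K}M\Big)(y_M^*)^2.
\]
Applying \eqref{str} from time $T$ gives
\[
\|u_{>M}\|_{\cS([0,T])}\lesssim\eps_M(T)+f_M+KM^{-1}y_{M/2}.
\]
By \eqref{small}, $\eps_M(T)\to0$ as $T\to\infty$. Thus $y_M\leq o(1)y_M^*$ as $M\to\infty$, and iteration gives the decay. The last assertion follows from $\sum_kk\|u_k\|_\cS<\infty$.
\end{proof}

\begin{theorem}\label{nocascade}
The solution of Theorem \ref{ap} cannot satisfy $\int_0^\infty N^3dt<\infty$.
\end{theorem}
\begin{proof}
For dyadic $n$, let $\varrho=\rho_{<n}[u]$ and $\cJ=\sum_{j<n}\lambda_j\im(\overline{u^j}\nabla u^j)$. The energy of these orbitals is
\[
E_n(t)=\sum_{j<n}\lambda_j\|\nabla u^j(t)\|_2^2+\frac12\int(V*\varrho)\varrho\,dx.
\]
Lemma \ref{regular} justifies the computation
\[
\frac d{dt}E_n=-2\int\cJ\cdot\nabla V*\rho_{\geq n}[u]\,dx.
\]
The function $u(t)$ is bounded in $H^2$, and its Fourier transform concentrates at the origin as $t\to\infty$. Hence $\|\nabla u(t)\|_2\to0$. By Hardy's inequality, $E_n(t)\to0$ for each $n$.

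Let $L,T\to\infty$ in Proposition \ref{tail}. By lower semicontinuity, we have on $[0,\infty)$
\[
\|\varrho\|_X\lesssim1,\qquad\|\rho_{\geq n}[u]\|_X\lesssim n^{-\frac1{2d}}.
\]
Since $\lambda_j/\omega_j=j^{\frac1{2d}-\frac\kappa2}$, we also have
\[
|\cJ-\xi(t)\varrho|\leq n^{\frac1{2d}-\frac\kappa2}|u|\,|(\nabla-i\xi(t))u|.
\]
Here $u\in L_t^\infty L_x^{2q}$, so the last product lies in $L_t^2L_x^s\subset X$. Therefore $\|\cJ\|_X\lesssim n^{\frac1{2d}-\frac\kappa2}$. By \eqref{Vmap},
\[
E_n(0)\lesssim\|\cJ\|_X\|\rho_{\geq n}[u]\|_X\lesssim n^{-\kappa/2}.
\]
As $V\geq0$, we have $\lambda_j\|\nabla u^j(0)\|_2^2\leq E_n(0)$ for all $n>j$. Letting $n\to\infty$ gives $u=0$, a contradiction.
\end{proof}

\section{No quasi-soliton case}\label{quasi}

\begin{theorem}\label{noquasi}
The solution of Theorem \ref{ap} cannot satisfy $\int_0^\infty N^3dt=\infty$.
\end{theorem}

\begin{proof}
Let $L$, $w$, $\widetilde W$ and $\cN=\cN_1+\cN_2$ be as in Proposition \ref{error}, so that $Y_L^2\lesssim K\sim L$. Fix a large dyadic $n$. We let $T\to\infty$ with $n$ fixed. The terms $o(\cdot)$ may depend on $n$, but implicit constants do not unless indicated. Write $D=\nabla-i\xi(t)$ and
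\[
\varrho=\rho_{<n}[w],\qquad\cJ=\sum_{j<n}\lambda_j\im(\overline{w^j}\nabla w^j),\qquad\Pi=\sum_{j<n}\lambda_j\re(\overline{\nabla w^j}\otimes\nabla w^j).
\]
We use the interaction Morawetz functional of \cite{CKSTT}, whose Hartree version appears in \cite{GV2}, formed from these orbitals only:
\[
\mathcal M(t)=\int a\cdot\cJ\,dx,\qquad a(t,x)=\int\frac{x-y}{|x-y|}\varrho(t,y)\,dy.
\]
Note that
\begin{equation}\label{abound}
\|a\|_\infty\leq\sum_{j<n}\lambda_j\lesssim n^{\frac1{2d}-\frac{3\kappa}2},\qquad\|Dw\|_2\lesssim L\bar\eps_L.
\end{equation}
Since $\int a\varrho\,dx=0$, we may replace $\cJ$ by $\cJ-\xi(t)\varrho$ in $\mathcal M$. Thus
\begin{equation}\label{Mbound}
\sup_{t\in I}|\mathcal M(t)|\lesssim_nL\bar\eps_L=o(K).
\end{equation}

\emph{The Morawetz identity.} The function $w$ has bounded Fourier support, and it satisfies
\begin{align*}
\partial_t\varrho&=-2\nabla\cdot\cJ+2\sum_{j<n}\lambda_j\im(\overline{w^j}\cN^j),\\
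\partial_t\cJ&=-2\nabla\cdot\Pi+\tfrac12\nabla\Delta\varrho-\varrho\nabla\widetilde W+\sum_{j<n}\lambda_j\re(\overline{\cN^j}\nabla w^j-\overline{w^j}\nabla\cN^j).
\end{align*}
Let $\mathsf H$ be the Hessian of $|x|$. Integrating by parts, we find, with a constant $c_d>0$,
\begin{align}
\frac{d\mathcal M}{dt}={}&2\iint\mathsf H(x-y):\big(\Pi(x)\varrho(y)-\cJ(x)\otimes\cJ(y)\big)\,dx\,dy+c_d\|\varrho\|_{\dot H^{(3-d)/2}}^2\label{m1}\\
&-\int\varrho\,a\cdot\nabla\widetilde W\,dx\label{m2}\\
&+\sum_{j<n}\lambda_j\re\int\overline{\cN^j}\,\Psi^j\,dx,\label{m3}
\end{align}
where
\[
\Psi=2a\cdot Dw+(\nabla\cdot a)w+2igw,\qquad g(t,y)=\int\frac{x-y}{|x-y|}\cdot(\cJ-\xi(t)\varrho)(t,x)\,dx.
\]
The two occurrences of $\xi(t)$ in $\Psi$ cancel each other, which is why we were free to insert them.

$\bullet$ \emph{Estimate of \eqref{m1}.} The matrix $\mathsf H=\mathsf H(x-y)$ is nonnegative. By the Cauchy--Schwarz inequality,
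\[
2\,|\mathsf H:\cJ(x)\otimes\cJ(y)|\leq\varrho(y)\,\mathsf H:\Pi(x)+\varrho(x)\,\mathsf H:\Pi(y).
\]
By symmetry in $x$ and $y$, the double integral in \eqref{m1} is nonnegative.

$\bullet$ \emph{Estimate of \eqref{m2}.} Write $\widetilde W=V*\varrho+W'$ with $W'=V*\rho_{\geq n}[w]+P_{\leq L}W_L^\hi$. The first part contributes
\[
-\frac12\iint\big(a(x)-a(x')\big)\cdot\nabla V(x-x')\varrho(x)\varrho(x')\,dx\,dx'.
\]
This is nonnegative, because $a$ is the gradient of a convex function and $-\nabla V(x)$ is a nonnegative multiple of $x$. By \eqref{Vmap} and Propositions \ref{tail} and \ref{error},
\[
\|\nabla W'\|_{L_t^2\dot H_x^{(d-3)/2}}\lesssim\big(n^{-\frac1{2d}}+o(1)\big)K^{1/2}.
\]
The operator $|\nabla|^{(3-d)/2}$ preserves positivity and $\varrho\geq0$, so $\|\varrho a\|_X\leq\|a\|_\infty\|\varrho\|_X$. With \eqref{abound}, we conclude that
\begin{equation}\label{force}
\Big|\int_I\!\int\varrho\,a\cdot\nabla W'\,dx\,dt\Big|\lesssim\big(n^{-3\kappa/2}+o(1)\big)K^{1/2}\|\varrho\|_X.
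\end{equation}

$\bullet$ \emph{Estimate of \eqref{m3}.} We claim that
\begin{equation}\label{Psi}
\|\Psi\|_{L_t^\infty L_x^2}+\|Q_{>L/64}\Psi\|_{L_t^2L_x^{2^*}}\lesssim_nL.
\end{equation}
By Proposition \ref{error}, this implies that the time integral of \eqref{m3} is $o(K)$.

Let $z(t)=\|Dw(t)\|_{2^*,2}$. Then
\[
\|z\|_{L^2(I)}\lesssim\sum_{k\leq L}k\|u_k\|_\cS\lesssim L^{1/2}Y_L\lesssim L.
\]
Splitting $w$ at an arbitrary frequency $k$ gives $\|w\|_{2^*,2}\lesssim k+z/k$. Together with Sobolev embedding, this yields
\[
\|w\|_{2^*,2}\lesssim\min\{L,z^{1/2}\}.
\]
Since $|x|^{-1}\in L^{d,\infty}$, H\"older's inequality gives
\[
\|\nabla\cdot a\|_\infty\lesssim_n\|w\|_{2^*,2},\qquad\|g\|_\infty\lesssim_nL,\qquad\|\nabla g\|_\infty\lesssim_nz.
\]
These bounds show that $\|\Psi\|_2\lesssim_nL$, and that the first two terms of $\Psi$ have $L^{2^*}$ norm $\lesssim_nz$. For the third term,
\[
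\|Q_{>L/64}(gw)\|_{2^*}\lesssim L^{-1}\|D(gw)\|_{2^*}\lesssim L^{-1}\big(\|g\|_\infty z+\|\nabla g\|_\infty\|w\|_{2^*}\big)\lesssim_nz.
\]
This proves \eqref{Psi}.

\emph{Conclusion.} The norm $\|\varrho\|_X$ is finite by Proposition \ref{tail}. Integrating the Morawetz identity over $I$, and using \eqref{Mbound} and \eqref{force}, we obtain
\[
\|\varrho\|_X^2\lesssim o(K)+\big(n^{-3\kappa/2}+o(1)\big)K^{1/2}\|\varrho\|_X.
\]
Hence
\begin{equation}\label{upper}
\limsup_{T\to\infty}K^{-1}\|\varrho\|_X^2\lesssim n^{-3\kappa}.
\end{equation}

On the other hand, $u\neq0$ and $\|u-w\|_2\leq\bar\eps_L$. By Theorem \ref{ap}(ii), there are $n_0$ and $C_1$ such that, for $n\geq n_0$ and large $T$,
\[
\int\varrho(t,x)\,\varphi\big(N(t)(x-x(t))/C_1\big)\,dx\gtrsim1\qquad(t\in I).
\]
The cutoff has $\dot H^{(d-3)/2}$ norm $\sim N(t)^{-3/2}$. Therefore $\|\varrho(t)\|_{\dot H^{(3-d)/2}}^2\gtrsim N(t)^3$, and $\|\varrho\|_X^2\gtrsim K$ with a constant independent of $n$. For large $n$ this contradicts \eqref{upper}.
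\end{proof}

Theorems \ref{ap}, \ref{nocascade} and \ref{noquasi} prove Theorem \ref{apriori}, and with it Theorem \ref{main}.

\end{document}
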